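\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Normal forms and simple length rigidity]{Birkhoff Normal Forms and Simple Length Rigidity for Analytic Surfaces without Focal Points}
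\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the periodic data of geodesic flows over closed real-analytic surfaces of genus at least 2 without conjugate points. We prove that the Birkhoff normal form at a single hyperbolic closed geodesic continues analytically along the whole positive axis, and that its mean value at infinity is the length of the corresponding geodesic of the uniformizing metric. We deduce that, in genus at least 3, an analytic metric without focal points is determined by the marked lengths of its \emph{simple} closed geodesics. This is false for smooth metrics. We also deduce that, among analytic Anosov surfaces with multiplicity-free length spectrum, the Laplace spectrum determines the conformal class up to finitely many possibilities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the geometric information carried by the periodic orbits of a geodesic flow. For closed surfaces without focal points, Chen, Kao and Park \cite{CKP} proved that the multiple $q\varphi^u$ of the geometric potential has a unique equilibrium state when $q<1$, and that this state is a limit of weighted regular periodic orbits. Each orbit enters through two numbers, its length and the integral of $\varphi^u$ along it. These are the first two terms of an infinite sequence of local invariants, the Birkhoff normal form. We show that, for analytic metrics, the full sequence at one orbit knows a global quantity: the length of that orbit after uniformization. This leads to rigidity theorems from very little periodic data.

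We first fix some terminology; see Sections \ref{sec:dyn} and \ref{sec:geo} for details. Throughout, $S$ is a closed oriented surface of genus at least 2, $\Gamma=\pi_1(S)$, and analytic means real-analytic. For a metric $g$ and $\gamma\in\Gamma$, let $\ell_g(\gamma)$ be the least length of a loop in the free homotopy class of $\gamma$. The \emph{uniformization} of $g$ is the metric $h$ of curvature $-1$ conformal to $g$. At a hyperbolic closed geodesic of an analytic metric without conjugate points, the Poincar\'e map has the form
\begin{equation}\label{eq:NF}
\mathsf N(\xi,\eta)=\big(e^{\chi(I)}\xi,\ e^{-\chi(I)}\eta\big),\qquad I=\xi\eta,\quad \chi(0)>0,
\end{equation}
in suitable analytic symplectic coordinates. The germ $\chi$ is the \emph{Birkhoff normal form}. Its constant term is the integral of $-\varphi^u$ along the orbit.

\begin{thmx}\label{thm:A}
Let $g$ be an analytic metric without conjugate points on $S$, with uniformization $h$. Let $\chi$ be the Birkhoff normal form of a primitive hyperbolic closed geodesic in the class $\gamma$. Then $\chi$ extends to a positive analytic function on $[0,\infty)$, and
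\[
\lim_{I\to\infty}\frac1I\int_0^I\chi(s)\,ds=\ell_h(\gamma).
\]
\end{thmx}

For instance, the normal forms at $9\,\mathrm{genus}(S)-9$ suitable closed geodesics determine the conformal class of an analytic Anosov metric, by \cite[Theorem 10.7]{FM}.

Our second result concerns the marked length spectrum problem of Burns and Katok \cite{BK}. On surfaces, the function $\ell_g$ determines $g$ in nonpositive curvature \cite{Ot,Cr,CFF} and among Anosov metrics \cite{GLP}. See \cite{Ca} for recent work on the subsets of $\Gamma$ that suffice. The most natural subset consists of the simple curves, whose number grows only polynomially with length. They determine hyperbolic metrics, and the flat metrics of quadratic differentials \cite{DLR}, both of which form finite-dimensional families. They do not determine smooth negatively curved metrics (Example \ref{ex:sharp}). We prove that they determine analytic ones.

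\begin{thmx}\label{thm:B}
Let $S$ have genus at least 3. Let $g_1,g_2$ be analytic metrics on $S$, each of which has no focal points or has Anosov geodesic flow. If $\ell_{g_1}(\gamma)=\ell_{g_2}(\gamma)$ for every nonseparating simple closed curve $\gamma$, then $g_1$ and $g_2$ are isometric by a map isotopic to the identity.
\end{thmx}

The statement is false in genus 2, because of the hyperelliptic involution.

Our last result concerns the Laplacian. Negatively curved surfaces have no nontrivial isospectral deformations \cite{GK}, and isospectral sets of surfaces are compact \cite{OPS}, although they need not be points \cite{Su}. Local rigidity results for the unmarked length spectrum appear in \cite{DDMO,Hu}. We call the length spectrum \emph{multiplicity-free} if distinct unoriented closed geodesics, iterates included, have distinct lengths. Under this hypothesis, Guillemin \cite{Gu} and Zelditch \cite{Z1} showed that the eigenvalues determine the normal forms at nondegenerate closed geodesics. Passing from normal forms to the metric is the difficult step. Zelditch \cite{Z2} did so for a class of analytic surfaces of revolution. Theorem \ref{thm:A} requires no symmetry.

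\begin{thmx}\label{thm:C}
Let $g_1,g_2$ be analytic Anosov metrics with multiplicity-free length spectra on closed oriented surfaces, with uniformizations $h_1,h_2$. Suppose that $g_1$ and $g_2$ have the same Laplace spectrum.
\begin{enumerate}
\item The metrics $h_1$ and $h_2$ have the same Laplace spectrum. In particular, given $g_1$, there are finitely many possibilities for the conformal class of $g_2$ up to diffeomorphism.
\item If the genus is at least 3, and $h_1$ lies outside a fixed countable union of proper analytic subsets of Teichm\"uller space, then $g_1$ and $g_2$ are isometric.
\end{enumerate}
\end{thmx}

The idea behind Theorem \ref{thm:A} is as follows. For small $I>0$, the geodesics with $\xi\eta=I$ envelop two convex caustics, one on each side of the closed geodesic. The \emph{complex} geodesics with $\xi\eta=I$ give a complex solution of the eikonal equation on the annulus between the caustics, and its periods encode $\chi$. We show that, without conjugate points, this annulus can be enlarged indefinitely and analytically. In the limit it fills the annular cover of $S$, and the eikonal equation becomes the Cauchy--Riemann equation. The same construction extends $I$ to all geodesics that do not cross the given one. This lets us glue local conjugacies in Theorem \ref{thm:B}.

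Several ingredients come from earlier work. Complex eikonals beyond a caustic are studied by Magnanini and Talenti \cite{MT}. Our annuli are holomorphic curves in the transport twistor space of \cite{BP,BMP}, which goes back to \cite{LM}, and they resemble the liquid regions of \cite{KO}. Reading a normal form from the lengths of orbits that shadow a homoclinic orbit is an idea from billiards \cite{DKL}. The plan of recovering the conformal class first follows \cite{PU,GLP}, and the last step of Theorem \ref{thm:B} is Katok's argument \cite{Ka}.

Sections \ref{sec:dyn} and \ref{sec:geo} collect background. Section \ref{sec:ann} introduces the annuli, and Sections \ref{sec:def} and \ref{sec:comp} prove that they can be deformed and do not degenerate. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in Sections \ref{sec:A}, \ref{sec:B} and \ref{sec:C}.

\section{Preliminaries of dynamics}\label{sec:dyn}

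We identify vectors and covectors using the metric. On $T^1S$, let $X$ be the geodesic vector field, $V$ the generator of rotation in the fibers, $\lambda=p\,dx$ the contact form, and $\omega=d\lambda$.

\begin{thm}[Moser \cite{Mos}]
An analytic area-preserving map with a hyperbolic fixed point and positive eigenvalues takes the form \eqref{eq:NF} in local analytic coordinates in which the area form is $d\xi\wedge d\eta$. The germ $\chi$ does not depend on these coordinates.
\end{thm}

We apply this to the Poincar\'e map of a closed geodesic of length $L$, with the area form $\omega$, and set
\[
\B(I)=L+\int_0^I\chi(s)\,ds .
\]
Reversing the geodesic exchanges $\xi$ and $\eta$ and does not change $\chi$.

\begin{thm}[\cite{DG}, {\cite[Theorem II]{Z1}}; see also \cite{ISZ}]\label{thm:wave}
Among metrics with nondegenerate closed geodesics and multiplicity-free length spectrum, the Laplace spectrum determines the lengths of the primitive closed geodesics and the classical Birkhoff normal form attached to each of these lengths.
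\end{thm}

\section{Preliminaries of surfaces without conjugate or focal points}\label{sec:geo}

\subsection{The space of geodesics}
Let $g$ be analytic without conjugate points, with curvature $K$. Geodesics of the universal cover $\wt S$ minimize, and two distinct ones meet at most once. The oriented geodesics form an analytic surface $\G$ with area form $\omega$. Its tangent vectors are normal Jacobi fields, which we regard as functions using the normal pointing to the left. Then $\omega(J_1,J_2)=J_1'J_2-J_1J_2'$. A nonzero Jacobi field with a zero is unbounded in both time directions \cite{Gr}.

By \cite{Mor}, each $\sigma\in\G$ stays uniformly close to a geodesic of $h$, so it has endpoints $\sigma^-,\sigma^+$ on the circle at infinity. A \emph{hyperbolic axis} is an oriented lift $o$ of a primitive hyperbolic closed geodesic. Its stabilizer is generated by an element $\gamma$ that translates it forward by $L=\ell_g(\gamma)$.

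\begin{prop}\label{prop:morse}
Let $o$ be a hyperbolic axis, and let $c$ be its image in the cylinder $A=\wt S/\langle\gamma\rangle$. Up to orientation, $c$ is the only complete geodesic of $A$ contained in a compact set. Every geodesic ray contained in a compact subset of $A$ is asymptotic to $c$ or to its reverse.
\end{prop}

\begin{proof}
The function $d(x,\gamma x)$ is smooth and proper on $A$. Its critical points lie on $\gamma$-invariant geodesics, so they are all global minima. Since $c$ is an isolated component of the set of minima, the mountain pass theorem shows that there are no others. By Morse \cite{Mor}, a minimal geodesic at bounded distance from $o$ is either periodic or asymptotic at its two ends to two distinct periodic ones. This gives the first claim. The second follows by applying the first to the limit set of the ray.
\end{proof}

\begin{prop}\label{prop:focal}
Suppose in addition that $g$ has no focal points or is Anosov.
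\begin{enumerate}
\item The map $\sigma\mapsto(\sigma^-,\sigma^+)$ is a homeomorphism onto the set of pairs of distinct points at infinity.
\item All but finitely many primitive closed geodesics are hyperbolic.
\item For a hyperbolic axis $o$, the sets $W^u(o)=\{\sigma^-=o^-\}$ and $W^s(o)=\{\sigma^+=o^+\}$ are analytic curves whose nonzero tangent Jacobi fields have no zeros. For disjoint hyperbolic axes $o,o'$, the curves $W^u(o)$ and $W^s(o')$ meet transversally at a single point, denoted $[o,o']$.
\end{enumerate}
\end{prop}

\begin{proof}
The Anosov case is standard. Without focal points, distinct geodesics with the same endpoints bound a flat strip, and a geodesic carries a nonzero bounded normal Jacobi field only if $K$ vanishes along it; see \cite[Section 3]{CKP}. The set $\{K=0\}$ is a proper analytic subset of $S$. It has empty interior and contains finitely many primitive closed geodesics, which gives (1) and (2). By (1), the sets in (3) are the unstable and stable manifolds of the fixed point $o$ of $\gamma^{-1}$. Their tangent Jacobi fields are bounded in one time direction, so they have no zeros. A tangency would force $K=0$ along $[o,o']$, hence along $o$, contradicting hyperbolicity.
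\end{proof}

\subsection{Moser charts}\label{sec:chart}
Let $o$ be a hyperbolic axis. The Poincar\'e map is the action of $\gamma^{-1}$ on $\G$ near $o$. Its eigenvectors are Jacobi fields without zeros, since a zero would recur periodically. Hence the eigenvalues are positive, and we obtain coordinates $(\xi,\eta)$ as in \eqref{eq:NF}. By equivariance, the chart extends to a local diffeomorphism from $\{|\xi\eta|<\ep\}$ to $\G$.

Let $J^u,J^s$ be the Jacobi fields $\partial_\xi,\partial_\eta$ along $o$. Their Wronskian is $1$, so $2\chi(0)=\int_0^L(J^uJ^s)^{-1}$. They therefore have the same sign, and we choose the chart so that both are positive. Thus the quadrant $\xi,\eta>0$ consists of geodesics to the left of $o$.

Over the chart, choose a time coordinate $r$ on $T^1\wt S$ with
\begin{equation}\label{eq:lambda}
\lambda=dr+\tfrac12(\xi\,d\eta-\eta\,d\xi).
\end{equation}
Pulling back by $\mathsf N$ adds $-I\,d\chi$ to the second term. As $\gamma$ preserves $\lambda$, it follows that
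\begin{equation}\label{eq:time}
\gamma^{-1}(\xi,\eta,r)=\big(\mathsf N(\xi,\eta),\ r-\B(I)+I\chi(I)\big).
\end{equation}

\section{Evanescent annuli}\label{sec:ann}

In Sections \ref{sec:ann}--\ref{sec:A}, the metric $g$ is analytic without conjugate points, and $o,\gamma,c,A$ are as in Proposition \ref{prop:morse}. In conformal coordinates,
\[
A=(\R/\mathbb Z)\times(0,m),\qquad g=\rho^2(dx_1^2+dx_2^2),\qquad m=\pi/\ell_h(\gamma).
\]

\subsection{Definition and periods}

\begin{defn}
An \emph{evanescent annulus} is a pair $(D,p)$, where $D\subset A$ is a compact essential annulus with analytic boundary and $p$ is a closed complex 1-form, analytic in the interior of $D$, with the following properties.
\begin{enumerate}
\item In the interior, $p=\cosh b\;e+i\sinh b\;e^\perp$, where $b>0$ and $(e,e^\perp)$ is a positive orthonormal frame. In particular $\langle p,p\rangle=1$ for the complex bilinear extension of $g$.
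\item Near each boundary point, $p=d(f_0+iy^{3/2}f_1)$, where $y$ is the distance to $\partial D$, the functions $f_0,f_1$ are real and analytic across $\partial D$, and $f_1\ne0$.
\item The period $k$ of $p$ along a core curve oriented like $c$ is positive.
\end{enumerate}
\end{defn}

We extend $b$ by zero to $A$. Substituting (2) in $\langle p,p\rangle=1$ gives $\partial_yf_0=0$ on $\partial D$ and $|\nabla f_0|^2=1+\frac94yf_1^2+O(y^2)$. Hence on $\partial D$ the form $p$ is the unit tangent vector, and the geodesic curvature towards $D$ is $\frac98f_1^2>0$. So both boundary curves are strictly convex and have length $k>L$.

Write $p=du+i\,dv$ on the lift $\wt D$. Then $u\circ\gamma=u+k$. The function $v$ descends to $D$, is constant on each boundary curve, and has no interior critical points. Let $t>0$ be its increase from the right boundary curve to the left one. We call $(k,t)$ the \emph{periods}.

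\begin{lem}\label{lem:convex}
\begin{enumerate}
\item The set $\wt D$ is convex and contains $o$. A geodesic tangent to $\partial\wt D$ meets $\wt D$ at one point only.
\item Every loop $\alpha$ in $A$ homotopic to $c^{\pm1}$ satisfies $k\le\int_\alpha\cosh b\,ds$.
\end{enumerate}
\end{lem}

\begin{proof}
Since the boundary is strictly convex, shortest paths in $\wt D$ are geodesics. So $\wt D$ is convex, and a tangent geodesic, which leaves it at once, cannot return. A shortest core curve of $D$ is a closed geodesic, hence equals $c$.

In the closure of a component of $\wt S\setminus\wt D$, a shortest path between boundary points follows the boundary, because any excursion would be a geodesic segment with ends in $\wt D$. On the boundary $u$ is arc length, so it is 1-Lipschitz for the path metric $d'$ of this component. The formula $u(x)=\inf_{x'}(u(x')+d'(x,x'))$, with $x'$ on the boundary, extends $u$ to $\wt S$. The extension satisfies $u\circ\gamma=u+k$ and has local Lipschitz constant at most $\cosh b$. This proves (2).
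\end{proof}

\begin{lem}\label{lem:limit}
Along any sequence of evanescent annuli with $k\to\infty$, we have $t/k\to m$, and the Euclidean area of $A\setminus D$ tends to zero.
\end{lem}

\begin{proof}
Let $w=\rho\sinh b/k$. On $D$ this is the Euclidean norm of $dv/k$. With respect to Euclidean area,
\[
\int_Aw^2=\frac1{k^2}\int_D\sinh^2b\;d\mathrm{vol}_g\le\frac1{k^2}\int_Ddu\wedge dv=\frac tk .
\]
Integration along vertical segments gives $\int_Aw\ge t/k$, so $t/k\le m$ by the Cauchy--Schwarz inequality. On a horizontal circle $\alpha$, Lemma \ref{lem:convex}(2) and $\cosh b\le1+\sinh b$ give $\int_\alpha w\,dx_1\ge1-\mathrm{length}_g(\alpha)/k$. Thus $\int_Aw\ge m-o(1)$ by Fatou's lemma, and
\[
0\le\int_A(w-1)^2\le \frac tk-m+o(1)\le o(1).
\]
Both claims follow.
\end{proof}

\begin{lem}\label{lem:bound}
For every $k_0$ there are a compact set $B\subset A$ and a constant $b_0$ such that $D\subset B$ and $b\le b_0$ whenever $k\le k_0$.
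\end{lem}

\begin{proof}
The cylinder $A$ is bi-Lipschitz to a hyperbolic one, so essential loops of length at most $k_0$ lie in a fixed compact annulus $B$.

Let $\varpi=\langle\nabla e,e^\perp\rangle$. The equation $dp=0$ reads
\[
\varpi(e)=\tanh b\;db(e^\perp),\qquad \varpi(e^\perp)=-\coth b\;db(e).
\]
Since $d\varpi=-K\,d\mathrm{vol}_g$, we obtain
\[
\operatorname{div}\big(\coth b\;db(e)\,e+\tanh b\;db(e^\perp)\,e^\perp\big)=K .
\]
On $\{b>1\}$, which is relatively compact in the interior of $D$, this equation has ellipticity constants $\tanh1$ and $\coth1$ and bounded right side. The weak maximum principle \cite[Theorem 8.16]{GT} bounds $b$ in terms of $\max|K|$ and the area and Sobolev constant of $B$.
\end{proof}

\subsection{The associated torus}
Let $A_\C$ be a small complexification of $A$, and let $\V=\{(x,p)\in T^*A_\C:\langle p,p\rangle=1\}$, with projection $\pi$ to $A_\C$. We use the coordinates $(x,\theta)$ given by $p=\rho(\cos\theta\,dx_1+\sin\theta\,dx_2)$. The objects $X,V,\lambda,\omega$ extend holomorphically to $\V$, and $\ker\omega=\C X$. The real points of $\V$ form $T^1A$. Let $Z=\pi^{-1}(A)$ be the set of points with real base point, and put $b=\Im\theta$ on $Z$. This agrees with our earlier use of $b$.

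A \emph{Lagrangian} is a complex surface in $\V$ on which $\omega$ vanishes, or equivalently one that is tangent to $X$. For an evanescent annulus, let $\T\subset Z$ be the union of the graphs of $p$ and $\bar p$. Let $C=\T\cap\{b=0\}$ and $\Sigma=\T\cap\{b>0\}$. The set $C$ consists of the positive unit tangent vectors to $\partial D$.

\begin{lem}\label{lem:fold}
\begin{enumerate}
\item The set $\T$ is an embedded analytic torus whose tangent planes meet $\C X$ trivially. It lies in a Lagrangian $\Lambda$ such that $\pi|_\Lambda$ is a local biholomorphism along $\T\setminus C$ and has a fold along $C$.
\item Conversely, suppose that a Lagrangian $\Lambda$ is invariant under complex conjugation and that $\pi|_\Lambda$ has a fold at a real point. Then the nearby nonreal points of $\Lambda\cap Z$ form the graphs of $d(f_0\pm iy^{3/2}f_1)$ over one side $y>0$ of an analytic curve, with $f_0,f_1$ real and analytic and $f_1\ne0$.
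\end{enumerate}
\end{lem}

\begin{proof}
(1) Over the interior of $D$, let $\Lambda$ be the complexified graph of $p$ or $\bar p$. There $\pi_*X=p$ is not a complex multiple of a real vector, which gives the claim on tangent planes. Near $\partial D$, take Fermi coordinates $(s,y)$ and put $y=\tau^2$. Then
\[
p=df_0+\tfrac32i\tau f_1\,dy+i\tau^3df_1 .
\]
Real values of $(s,\tau)$ parametrize $\T$, and complex values parametrize $\Lambda$. At $\tau=0$ the tangent plane of $\T$ is spanned by $iV$ and $X\pm\frac98f_1^2V$.

(2) Let $(s,y)$ be Fermi coordinates along the curve of critical values, with the real points of $\Lambda$ lying over $y\le0$. There are coordinates $(s,\tau)$ on $\Lambda$ with $y=\tau^2$, in which conjugation is $(\bar s,-\bar\tau)$. Choose a primitive of $\lambda|_\Lambda$ that is real at real points. Its $\tau$-derivative vanishes at $\tau=0$, so it has the form $f_0(s,\tau^2)+i\tau^3f_1(s,\tau^2)$ with $f_0,f_1$ real. Finally, $f_1\neq0$ because $\Lambda$ is immersed.
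\end{proof}

By (1), the torus $\T$ maps locally onto a complex curve in the space of orbits of $X$. It is thus a Riemann surface, on which holomorphic first integrals of $X$ are holomorphic. Let $\M$ be the space of evanescent annuli, with the metrizable topology of $C^\infty$ convergence of the tori $\T$.

\begin{lem}\label{lem:start}
For small $I>0$ there is an evanescent annulus with periods $k=\B(I)$ and $t=\pi I$. It depends continuously on $I$ and shrinks to $c$ as $I\to0$. The geodesics tangent to its boundary are those with $\xi\eta=I$.
\end{lem}

\begin{proof}
Let $(s,\nu)$ be Fermi coordinates along $o$. Near the orbit, $(s,\xi,\eta)$ are holomorphic coordinates on the lift of $\V$, and $\nu=\xi J^u(s)+\eta J^s(s)+O(|\xi|^2+|\eta|^2)$. The equation $\xi\eta=I$ defines a $\gamma$-invariant Lagrangian. On it, put $\xi=\sqrt I e^w$ and $\eta=\sqrt Ie^{-w}$. Then
\[
\nu/\sqrt I=2\sqrt{J^uJ^s}\,\cosh(w-w_0(s))+O(\sqrt I),\qquad e^{2w_0}=J^s/J^u .
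\]
Fix a real $s$. The leading term has two nondegenerate critical points on the circle $\Re w=w_0$, joined by two conjugate arcs that map diffeomorphically onto the open interval between the critical values. This configuration is stable under holomorphic perturbations that commute with conjugation. As $s$ varies, the arcs form a torus in $Z$. By Lemma \ref{lem:fold}(2), its half with $b>0$ is an evanescent annulus.

On the Lagrangian, \eqref{eq:lambda} gives $\lambda=dr-I\,dw$. By \eqref{eq:time}, the map $\gamma$ changes $w$ by $-\chi$ and $r$ by $\B-I\chi$, so $k=\B(I)$. The period of $\lambda$ around the circle $s=\mathrm{const}$ is $\pm2\pi iI$. It is also the integral of $\pm(p-\bar p)$ across $D$, which is $\pm2it$.
\end{proof}

\section{The deformation property}\label{sec:def}

We use the usual argument for the unobstructedness of complex Lagrangian submanifolds; compare \cite{Hi}.

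\begin{prop}\label{prop:open}
The map $k:\M\to(L,\infty)$ is a local homeomorphism. In the coordinate $k$, the period $t$ is analytic with $dt/dk\neq0$. The curves $\partial D$ vary analytically, with nowhere vanishing normal velocity.
\end{prop}

\begin{proof}
Fix a torus $\T$. Let $E\to\T$ be the Euclidean orthogonal complement of $T\T\oplus\C X$ in the coordinates $(x,\theta)$. This is an analytic real plane bundle, invariant under conjugation. Since $T\T$ maps to a complex line in the symplectic plane $T\V/\C X$, the map $w\mapsto\iota_w\omega|_\T$ identifies $E$ with the bundle of $(1,0)$-forms on $\T$.

Consider the map $w\mapsto(\mathrm{id}+w)^*\omega$ from small $C^{1,1/2}$ sections of $E$ to complex $C^{1/2}$ two-forms with integral zero. It is a real-analytic map of Banach spaces. Its derivative at $0$ is $w\mapsto d(\iota_w\omega)$, that is, the operator $\bar\partial$ on $(1,0)$-forms. This operator is onto, and its kernel is the complex line of holomorphic 1-forms. By the implicit function theorem, the zeros of our map form an analytic manifold of real dimension two.

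The derivative of a period of $\lambda$ along this manifold is the corresponding period of $\iota_w\omega$. A nonzero holomorphic 1-form on a torus has no zeros and has nonzero period on every nontrivial cycle. So the period $k\in\C$ of $\lambda$ on the core cycle is a coordinate on the zero set. Conjugation acts by $k\mapsto\bar k$, and therefore real values of $k$ give the tori invariant under conjugation.

In local holomorphic first integrals, each deformed torus is a complex curve $z_2=F_k(z_1)$. The formula $F_k(z)=\frac1{2\pi i}\oint z_2\,dz_1/(z_1-z)$, with the integral taken over the image of a fixed loop in $\T$, shows that $F_k(z)$ is jointly analytic in $(k,z)$. The local orbits of $X$ through these tori thus form an analytic family of Lagrangians $\Lambda_k$ deforming $\Lambda$. Folds and local biholomorphisms are stable. So for real $k$, by Lemma \ref{lem:fold}, the closure of the set of nonreal points of $\Lambda_k\cap Z$ near $\T$ is the torus of an evanescent annulus, and it depends continuously on $k$.

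Conversely, any torus in $\M$ near $\T$ can be slid along complex orbits of $X$ onto the graph of a small section of $E$. It therefore belongs to this family. Sliding does not change the periods, so $t$ is analytic in $k$, with nonzero derivative.

Finally, the real curves of $\Lambda_k$ in $\G$ move transversally to themselves, because $\iota_w\omega$ has no zeros. The Jacobi field tangent to such a curve vanishes where the geodesic touches $\partial\wt D$. Hence the Jacobi field of the variation in $k$ does not vanish there. Its value is the normal velocity of $\partial D$.
\end{proof}

\section{The compactness property}\label{sec:comp}

\subsection{Tubes}
The absence of conjugate points enters through the following construction. Let $\sigma\in\G$, and let $Y$ be a Jacobi field that is positive on an interval $[r_-,r_+]$. Choose analytic coordinates $z=(z_1,z_2)$ on $\G$, centered at $\sigma$, and view them as first integrals of the flow. Along $\sigma$, the functions $dz_1(V),dz_2(V)$ are independent Jacobi fields, and we arrange that $dz_1(V)=Y$.

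The map $z$ extends holomorphically to a neighborhood of the orbit segment in the lift of $\V$. Let $r$ be a time coordinate near the segment, extended to $Z$ independently of $b$. The \emph{tube} $U$ is the set of points of $Z$ near the segment with $r_-\le r\le r_+$ and $|z|\le\delta$. By Taylor expansion in $b$, there is $C_0$ such that, for all small $\delta$,
\begin{equation}\label{eq:wedge}
\Im z_1=b\,\big(Y(r)+O(\delta)\big),\qquad |\Im z|\le C_0|\Im z_1|\qquad\text{on }U .
\end{equation}
The map
\begin{equation}\label{eq:emb}
\Psi=(\Re z,\ \Im z_1,\ \Im z_2/\Im z_1)
\end{equation}
is analytic across $b=0$. Along the segment its last component is $dz_2(V)/Y$, whose derivative is a nonzero constant divided by $Y^2$. Hence $\Psi$ embeds a neighborhood of $U$ when $\delta$ is small. In particular, $z$ is injective on $U\cap\{b\ne0\}$.

For $P\in\R^2$, define the pluriharmonic function $H_P=\Im z_1+\Re\sum_j(z_j-P_j)^2$. By \eqref{eq:wedge},
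\begin{equation}\label{eq:barrier}
H_P=\Im z_1+|z-P|^2-2|\Im z|^2\ge(1-2C_0\delta)\Im z_1+|z-P|^2\qquad\text{on }U\cap\{b\ge0\}.
\end{equation}

\subsection{Convergence of annuli}

\begin{prop}\label{prop:proper}
The map $k:\M\to(L,\infty)$ is proper.
\end{prop}

\begin{proof}
Let $(D_n,p_n)$ have periods $k_n\to k\in(L,\infty)$, with associated sets $\T_n,C_n,\Sigma_n$. By Lemma \ref{lem:bound}, the functions $b$ are uniformly bounded, and the $D_n$ lie in a compact subset of the interior of a compact annulus $B$. We pass to subsequences freely, and use the same notation for lifts to $\wt S$. We may assume that $C_n$ has a Hausdorff limit $C_\infty$.

\smallskip\noindent\emph{Step 1: the geodesic $\sigma$ of any $q\in C_\infty$ leaves $B$ in both time directions.}
Otherwise $\sigma$ is asymptotic to $c^{\pm1}$. For large $n$, some geodesic tangent to $\partial D_n$ then contains a segment of length $L$ that can be closed, by an arbitrarily short arc, to a loop homotopic to $c^{\pm1}$. By Lemma \ref{lem:convex}(1), $b=0$ on the segment. Lemma \ref{lem:convex}(2) gives $k\le L$, a contradiction.

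\smallskip\noindent\emph{Step 2: near $q\in C_\infty$, the tori $\T_n$ converge smoothly and with multiplicity one.}
Take a tube $U$ around a segment of $\sigma$ that contains $q$ and has both ends outside $B$. A positive Jacobi field exists on this segment because there are no conjugate points. By \eqref{eq:emb}, Lemma \ref{lem:convex}(1) and Lemma \ref{lem:fold}(1), the map $z$ is an injective immersion on $\T_n\cap U$. As $\T_n$ misses the ends of $U$, its image $E_n$ is a closed complex curve in the ball $|z|<\delta$. It is invariant under conjugation and contains real points tending to $0$.

We claim that any two real points $z,z'$ of $E_n$ satisfy
\begin{equation}\label{eq:lip}
|z_2-z_2'|\le C_0|z_1-z_1'| .
\end{equation}
Since $\sigma$ is not the axis, for small $\delta$ both geodesics are tangent to the same boundary component of $\wt D_n$, which lies on the same side of both. Each point of tangency therefore lies weakly on that side of the other geodesic. In Fermi coordinates along $\sigma$ both geodesics are graphs, so they meet between the two points of tangency. There their tangent vectors are joined by a short arc in a fiber. Integrating $dz(V)$ along this arc gives \eqref{eq:lip}, after enlarging $C_0$ if necessary.

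By \eqref{eq:lip} there is $r_0>0$ such that, for large $n$, the closed balls of radius $r_0$ about the points $P=(0,\pm\delta/2)$ lie in $|z|<\delta$ and contain no real point of $E_n$. Apply the minimum principle on the part of $E_n$ in such a ball where $b>0$. By \eqref{eq:barrier}, $H_P\ge r_0^2$ there. On the other hand, by \eqref{eq:wedge}, a point of $E_n$ with $|z_1|\le\ep$ and $|z_2|=\delta/2$ is within $O(\ep)$ of one of these points $P$, so $H_P=O(\ep)$ at it and at its conjugate. For a small $\ep$ independent of $n$, there is thus no such point.

It follows that $z_1$ maps $E_n\cap\{|z_1|<\ep,\ |z_2|<\delta/2\}$ properly onto the disc $|z_1|<\ep$. Over a real value all preimages are real by \eqref{eq:wedge}, and there is at most one by \eqref{eq:lip}. So the degree is one, and this piece of $E_n$ is a graph $z_2=F_n(z_1)$ with $|F_n|<\delta/2$. By Montel's theorem, $F_n\to F$. The functions $\Im F_n/\Im z_1$ also converge smoothly on compact subsets, since $F_n$ is real on the real axis. Applying $\Psi^{-1}$ proves Step 2.

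Finitely many of these boxes cover $C_\infty$. Hence $C_\infty$ consists of two analytic circles, and $C_n\to C_\infty$ smoothly.

\smallskip\noindent\emph{Step 3: the limiting Lagrangian $z_2=F(z_1)$ has a fold at $q$.}
Let $\nu(z_1)$ be the position at which the geodesic $(z_1,F(z_1))$ crosses the normal to $\sigma$ at $\pi(q)$. Let $d$ be the order of its zero at $0$. Since $q$ is a limit of critical points of the projections, $d\ge2$. We must show that $d=2$.

If $\nu\equiv0$, an arc of $C_\infty$ lies in a fiber of $T^1A$, and by analyticity so does a whole component. This is impossible, because the components of $C_n$ project to essential loops. So $d$ is finite.

For large $n$, choose an interior point $x$ of $D_n$ close to $\pi(q)$. By Rouch\'e's theorem, the Lagrangian $z_2=F_n(z_1)$ has $d$ points near $q$ over $x$, counted with multiplicity. They lie in $U$, since $x$ is real. None is real, because tangent geodesics do not enter $\wt D_n$. Each has the same value of $z$ as a point of $\T_n\cap U$, and so equals that point by the injectivity of $z$. Over $x$ the torus $\T_n$ has two points, and both are simple by Lemma \ref{lem:fold}(1). Thus $d=2$.

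\smallskip\noindent\emph{Step 4: away from $C_\infty$, the function $b$ is bounded below on $\Sigma_n$.}
Let $\mathcal U$ be an open neighborhood of $C_\infty$ in $Z$, relatively compact in the union of the boxes of Step 2. By that step, $b\ge b_*>0$ on $\Sigma_n\cap\partial\mathcal U$ for large $n$. Let $q_n$ minimize $b$ on the compact set $\Sigma_n\setminus\mathcal U$. Suppose that $b(q_n)\to0$. Then we may assume $q_n\to\sigma'(0)$ for a geodesic $\sigma$.

There are $r_-<0<r_+$ and a Jacobi field $Y>0$ on $[r_-,r_+]$, with $Y(0)=1$, such that at each end either $\sigma$ is outside $B$ or $Y\ge3$. Indeed, if $\sigma$ covers $c^{\pm1}$, take a multiple of $J^u+J^s$. Otherwise $\sigma$ leaves $B$ by Proposition \ref{prop:morse}, say at a time $r_-<0$. Take $Y$ vanishing at $r_--1$. It is unbounded in forward time, which provides $r_+$.

Form the corresponding tube $U$, and put $P=\Re z(q_n)$. The function $H_P$ is harmonic on $\Sigma_n$, and $H_P(q_n)\le(1+o(1))\,b(q_n)$. Consider the boundary in $\Sigma_n$ of the compact set $(\Sigma_n\setminus\mathcal U)\cap U$. For small $\delta$ and large $n$, the estimates \eqref{eq:wedge} and \eqref{eq:barrier} give:
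\begin{itemize}
\item $H_P\ge\delta^2/4$ where $|z|=\delta$;
\item $H_P\ge \frac12b_*\min Y$ on $\partial\mathcal U$;
\item $H_P\ge2b\ge2b(q_n)$ where $r=r_\pm$.
\end{itemize}
This contradicts the minimum principle for large $n$.

\smallskip\noindent\emph{Step 5: the limit.}
By Steps 2 and 3, the curves $\partial D_n$ converge smoothly to two immersed analytic curves. These are embedded and disjoint. Indeed, a double point would be a tangency, so by Step 2 the set $C_\infty$ would contain two opposite vectors. Their common geodesic differs from the axis and lies on one side of it, say the left. Both vectors then come from left boundary curves, so the axis lies to the right of both, which is absurd.

The limit curves therefore bound an annulus $D$. In the interior of $D_n$, the closedness of $\Re p_n$ reads
\[
\operatorname{div}\Big(\frac{\sqrt{1+|\nabla v_n|^2}}{|\nabla v_n|}\,\nabla v_n\Big)=0 .
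\]
On compact subsets of the interior of $D$, the quantity $|\nabla v_n|=\sinh b$ is bounded above and away from zero, by Steps 2--4. The equation is uniformly elliptic and analytic in that range. Interior estimates \cite{GT} give smooth convergence of a subsequence to a solution, which is analytic by elliptic regularity. By Step 3 and Lemma \ref{lem:fold}(2), the limit has the required form at $\partial D$. It is an evanescent annulus, and $\T_n$ converges to its torus.
\end{proof}

\section{Analytic continuation and the proof of Theorem A}\label{sec:A}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Propositions \ref{prop:open} and \ref{prop:proper}, the map $k:\M\to(L,\infty)$ is a covering. The family of Lemma \ref{lem:start} therefore extends to a continuous section $(D_k,p_k)$, $k\in(L,\infty)$. Its period $t(k)$ is analytic with nonvanishing derivative, and $t(\B(I))=\pi I$ for small $I>0$. Hence $t'>0$ everywhere. By Lemma \ref{lem:limit}, $t(k)/k\to m$.

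So $I\mapsto t^{-1}(\pi I)$ continues $\B$ analytically to $[0,\infty)$. Its derivative is positive and continues $\chi$. Finally, $\B(I)/I=\pi k/t\to\pi/m=\ell_h(\gamma)$.
\end{proof}

The proof also extends the first integral $I$. The endpoints of $o$ divide the circle at infinity into a left and a right open arc. The \emph{left quadrant} of $o$ is the set of $\sigma\in\G$ with both endpoints in the left arc, in the order $o^-,\sigma^-,\sigma^+,o^+$. The \emph{right quadrant} is defined in the same way.

\begin{prop}\label{prop:integral}
The function $I=\xi\eta$ extends to an analytic submersion from each quadrant of $o$ onto $(0,\infty)$. Its level curves are connected, $\gamma$-invariant and compact modulo $\gamma$. Every Jacobi field tangent to a level curve has a zero.
\end{prop}

\begin{proof}
The sets $\wt D_k$ shrink to $o$ as $k\to L$, so by Proposition \ref{prop:open} they are strictly increasing. Their union is convex, and it is dense by Lemma \ref{lem:limit}. It is therefore all of $\wt S$.

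Consider the geodesics positively tangent to the left boundary of some $\wt D_k$. By Step 1 of Proposition \ref{prop:proper}, applied to a constant sequence and an arbitrarily large $B$, their endpoints differ from $o^\pm$. The order of the endpoints is constant in this connected family, so they lie in the left quadrant. Conversely, a geodesic in the left quadrant misses $o$ and diverges from it at both ends. So it is tangent to $\wt D_k$ for exactly one $k$, and we set $I=t(k)/\pi$. The remaining claims follow from Lemma \ref{lem:start} and the proof of Proposition \ref{prop:open}. The right quadrant is treated in the same way.
\end{proof}

\section{Simple closed geodesics and the proof of Theorem B}\label{sec:B}

In this section all metrics are as in Proposition \ref{prop:focal}. For a hyperbolic axis $o$, write $I_o$ for its first integral. It is analytic on a neighborhood of the two closed quadrants, whose boundaries make up $W^u(o)\cup W^s(o)$. For disjoint hyperbolic axes $o,o'$, transversality shows that $(I_o,I_{o'})$ are coordinates on $\G$ near $[o,o']$.

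\subsection{Lengths of twisted curves}
Let $a_1,\dots,a_N$ be disjoint hyperbolic simple closed geodesics, and let $d$ be a simple closed curve crossing each exactly once. A lift of $d$, with deck transformation $\beta$, crosses a sequence of their lifts $o_i$, $i\in\mathbb Z$. Orient $o_1,\dots,o_N$ arbitrarily, and the others so that $o_{i+N}=\beta o_i$. We call these data a \emph{cycle} of length $N$. If $\gamma_i$ is the forward generator for $o_i$, the elements
\[
\beta_n=\gamma_1^{n_1}\cdots\gamma_N^{n_N}\beta,\qquad n=(n_1,\dots,n_N),
\]
represent images of $d$ under products of Dehn twists. So they are simple and nonseparating.

Choose charts $(\xi_i,\eta_i,r_i)$ as in Section \ref{sec:chart}, equivariantly under $\beta$. Near $[o_i,o_{i+1}]$, the coordinates $\xi_i$ and $\eta_{i+1}$ are nonvanishing analytic functions of $(I_i,I_{i+1})$. Define there
\[
W_i=I_i\log|\xi_i|+I_{i+1}\log|\eta_{i+1}|-\tfrac12(I_i+I_{i+1})-(r_i-r_{i+1}).
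\]
Comparing \eqref{eq:lambda} in the two charts gives
\[
dW_i=\log|\xi_i|\,dI_i+\log|\eta_{i+1}|\,dI_{i+1}.
\]
Put $\W(I_1,\dots,I_N)=\sum_{i=1}^NW_i(I_i,I_{i+1})$, with indices modulo $N$. Then
\begin{equation}\label{eq:dW}
\partial\W/\partial I_i=\log|\xi_i(I_i,I_{i+1})|+\log|\eta_i(I_{i-1},I_i)| .
\end{equation}

\begin{lem}\label{lem:length}
If all $n_i$ are large, then $\ell_g(\beta_n)$ is the value of
\[
\mathcal F_n(I)=\sum_{i=1}^N\big(n_i\B_i(I_i)+I_i\log|I_i|-I_i\big)-\W(I)
\]
at a critical point with $I_i=-(c_i+o(1))e^{-n_i\chi_i(0)}$, where the $c_i$ are positive constants.
\end{lem}

\begin{proof}
We look for geodesics $\sigma_i$ near $[o_i,o_{i+1}]$ with $\sigma_i=\gamma_i^{-n_i}\sigma_{i-1}$ and $\sigma_N=\beta\sigma_0$. Then $\sigma_0$ is the axis of $\beta_n$. If $\sigma_i$ has coordinates $(I_i,I_{i+1})$, these conditions read
\[
I_i=\xi_i(I_i,I_{i+1})\,\eta_i(I_{i-1},I_i)\,e^{-n_i\chi_i(I_i)} .
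\]
The contraction principle solves this system for large $n_i$. We have $\xi_i\eta_i<0$, because $o_{i-1}$ and $o_{i+1}$ lie on opposite sides of $o_i$. This gives the asymptotics, and by \eqref{eq:dW} the solution is a critical point of $\mathcal F_n$. Following the time coordinate around the cycle with \eqref{eq:time}, we find
\[
\ell_g(\beta_n)=\sum_{i=1}^N\Big(n_i\big(\B_i(I_i)-I_i\chi_i(I_i)\big)+(r_i-r_{i+1})(\sigma_i)\Big).
\]
By the definition of $W_i$ and the system above, this equals $\mathcal F_n(I)$.
\end{proof}

From now on $g_1,g_2$ satisfy the hypotheses of Theorem \ref{thm:B}. We identify their axes by means of the endpoints, and use superscripts to indicate the metric.

\begin{lem}\label{lem:equal}
For any cycle whose curves $a_i$ are hyperbolic for both metrics, $\B_i^1=\B_i^2$ and $\W^1=\W^2$.
\end{lem}

\begin{proof}
First let $N=1$. At the critical point $I$, the length is $nL-\W(0)-I+O(nI^2)$. So the two metrics have the same $L$ and $\W(0)$, and the ratio of their critical points tends to $1$. Between these points, both functions $\mathcal F_n^j$ are concave, and they have equal maxima. Hence $\mathcal F_n^1-\mathcal F_n^2$ vanishes at some intermediate point $J_n$:
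\[
n\,(\B^1-\B^2)(J_n)=(\W^1-\W^2)(J_n),\qquad |J_n|\asymp e^{-n\chi(0)} .
\]
If $\B^1\neq\B^2$, a meromorphic germ would take the value $n$ at $J_n$ for all large $n$. This is impossible, so $\B^1=\B^2$.

For general $N$, apply this to each $a_i$ separately to get $\B^1_i=\B^2_i$. The Hessian of $\mathcal F^j_n$ is $\operatorname{diag}(1/I_i+O(n_i))+O(1)$, which is negative definite on the segment between the two critical points. As before, $\W^1-\W^2$ vanishes at a point with $|I_i|\asymp e^{-n_i\chi_i(0)}$. Suppose that this germ is nonzero. Let $n\to\infty$ along an integer ray for which one monomial of its Taylor series has strictly smallest weight. That monomial dominates the rest of the series, a contradiction.
\end{proof}

\subsection{Local conjugacies}
Let $o$ be a hyperbolic axis with $\chi^1=\chi^2$. A \emph{local conjugacy at $o$} is a germ along $W^u(o)\cup W^s(o)$ of a map $\G^1\to\G^2$ given in Moser charts by
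\[
(\xi,\eta)\mapsto\big(e^{\vartheta(I)}\xi,\ e^{-\vartheta(I)}\eta\big),
\]
where $\vartheta$ is an analytic germ. It is symplectic, commutes with $\gamma$, and preserves $I_o$, $W^u(o)$ and $W^s(o)$. It is determined by its germ at any one point.

For disjoint axes $o,o'$ that are hyperbolic for both metrics, let $\kappa_{o,o'}:\G^1\to\G^2$ be the germ at $[o,o']$ that is the identity in the coordinates $(I_o,I_{o'})$.

\begin{lem}\label{lem:match}
In a cycle as in Lemma \ref{lem:equal} with $N\ge3$, there is for each $i$ a local conjugacy at $o_i$ that agrees with both $\kappa_{o_{i-1},o_i}$ and $\kappa_{o_i,o_{i+1}}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:equal} and \eqref{eq:dW},
\[
\log\frac{\xi_i^2}{\xi_i^1}(I_i,I_{i+1})=-\log\frac{\eta_i^2}{\eta_i^1}(I_{i-1},I_i).
\]
The ratios are positive by our normalization of the charts. Since $N\ge3$, the three variables are independent. So both sides equal a function $\vartheta(I_i)$, which defines the required conjugacy.
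\end{proof}

\begin{lem}\label{lem:extend}
A local conjugacy $\Phi$ at $o$ that agrees with $\kappa_{o,o'}$ or with $\kappa_{o',o}$ extends analytically and symplectically to the closed quadrant of $o$ on the side of $o'$.
\end{lem}

\begin{proof}
We treat $\kappa_{o,o'}$; the other case is symmetric. For either metric, let $\tau$ be the intersection of $W^s(o')$ with the closed quadrant. It is an arc starting at $[o,o']$. It is transverse to the level curves of $I_o$, by the statements on zeros of Jacobi fields in Propositions \ref{prop:focal} and \ref{prop:integral}. It meets each level curve, because such a curve is connected and $\gamma$-invariant, so that its forward endpoints sweep out the whole arc at infinity.

Thus $I_o$ and the time along its Hamiltonian flow, measured from $\tau$, are global analytic symplectic coordinates on the quadrant, with range $(0,\infty)\times\R$. Identify the two quadrants by these coordinates. The germ $\Phi$ preserves $I_o$ and its flow, and it sends $\tau$ to $\tau$ near $[o,o']$. So it agrees with this identification where $I_o$ is small.
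\end{proof}

\subsection{Gluing}
Choose a pants decomposition of $S$ whose dual graph is a simple 3-connected cubic graph: the complete graph on four vertices in genus 3, and a prism in higher genus. This is where the genus assumption is used. After applying a high power of a pseudo-Anosov map, we may assume that all its curves are hyperbolic for both metrics. Each pair of pants contains three disjoint \emph{seams}, joining its boundary curves in pairs. In this subsection, an axis means a lift of a pants curve. Two axes are \emph{adjacent} if a lift of a seam joins them. The curves and seams cut $S$ into discs, so any two axes are connected by a chain of adjacent ones.

\begin{lem}\label{lem:canonical}
For each oriented axis $o$ there is a unique local conjugacy $\Phi_o$ that agrees with $\kappa_{o,o'}$ and $\kappa_{o',o}$ for every adjacent oriented axis $o'$. It extends analytically to both closed quadrants of $o$. If an adjacent $o'$ belongs to a quadrant of $o$, then $\Phi_o=\Phi_{o'}$ near $o$ and near $o'$.
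\end{lem}

\begin{proof}
Let $o'$ and $o''$ be adjacent to $o$ on the left and on the right, with any orientations. They determine three consecutive edges of the dual graph. Deleting the two ends of the middle edge leaves the graph connected, so these edges lie on an embedded circuit, of length at least 3. Joining the corresponding seams gives a cycle in which $o'',o,o'$ are consecutive, up to translating $o'$ and $o''$ by the stabilizer of $o$. Local conjugacies commute with this stabilizer. So by Lemma \ref{lem:match}, one of them agrees with both $\kappa_{o'',o}$ and $\kappa_{o,o'}$. It is determined by either germ, and so depends on neither $o'$ nor $o''$. Call it $\Phi_o^+$. Running through the cycles in the other direction gives $\Phi^-_o$, which agrees with all $\kappa_{o',o}$ and $\kappa_{o,o''}$. By Lemma \ref{lem:extend}, each of $\Phi_o^\pm$ extends to both closed quadrants.

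Now orient the left neighbor $o'$ so that it lies in the left quadrant of $o$. Let $R$ be the closed rectangle of geodesics that start between $o^-$ and $o'^-$ and end between $o^+$ and $o'^+$. It lies in a closed quadrant of each axis, and its corners are $o$, $o'$, $[o,o']$ and $[o',o]$. The maps $\Phi_o^+$ and $\Phi_{o'}^+$ both equal $\kappa_{o,o'}$ near $[o,o']$. By analyticity they agree near $R$. Near $[o',o]$, this common map preserves $W^s(o)$, $W^u(o')$, $I_o$ and $I_{o'}$, so it equals $\kappa_{o',o}$. Hence $\Phi_o^+=\Phi_o^-$, and we call this map $\Phi_o$. The agreement near $R$ also gives the last claim.
\end{proof}

\begin{prop}\label{prop:MLS}
We have $\ell_{g_1}=\ell_{g_2}$ on all of $\Gamma$.
\end{prop}

\begin{proof}
For an open arc $J=(x,y)$ of the circle at infinity, oriented counterclockwise, let $\Delta(J)$ be the connected open set of $\sigma\in\G^1$ with $x<\sigma^-<\sigma^+<y$. If there is an axis $o$ from $x$ to $y$, then $\Delta(J)$ is one of its quadrants, and we let $\Phi_J=\Phi_o|_{\Delta(J)}$. Each unoriented axis has two such arcs. Call two unoriented axes \emph{concordant} if $\Phi_J=\Phi_{J'}$ on $\Delta(E)$ whenever $J,J'$ are arcs of the two axes and $E$ is a component of $J\cap J'$. By analyticity, it is enough to check this on $\Delta(E')$ for one small subarc $E'$ of each $E$. Hence concordance is transitive.

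Adjacent axes are concordant. Indeed, there are four arcs $E$. Let $o,o'$ be the oriented axes of $J,J'$. If $E$ lies between the two axes, the geodesic joining its ends is $[o,o']$ or $[o',o]$. Otherwise that geodesic is $o$ or $o'$, and each of these belongs to a quadrant of the other. In both cases it lies in the closure of $\Delta(E)$, and $\Phi_o=\Phi_{o'}$ near it by Lemma \ref{lem:canonical}.

So all axes are concordant. The sets $\Delta(J)$ cover $\G^1$, because every open arc contains both ends of some axis. The maps $\Phi_J$ therefore glue to a symplectic local diffeomorphism $\Phi:\G^1\to\G^2$. It is $\Gamma$-equivariant, by the uniqueness in Lemma \ref{lem:canonical}. So it sends geodesics fixed by an element of $\Gamma$ to geodesics fixed by the same element. These are dense and $\G^1$ is connected, so $\Phi$ is the identification by endpoints, possibly followed by reversal. That identification consequently preserves the measure $|\omega|$.

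By Crofton's formula, $4\ell_g(\gamma)$ is the $|\omega|$-measure, modulo $\gamma$, of the set of geodesics whose endpoints separate the fixed points of $\gamma$ at infinity. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $h_j$ be the uniformization of $g_j$. Every nonseparating simple curve is crossed exactly once by some simple curve. By Proposition \ref{prop:focal}(2), Lemma \ref{lem:equal} and Theorem \ref{thm:A}, the functions $\ell_{h_1}$ and $\ell_{h_2}$ agree on all but finitely many nonseparating simple curves. For any simple curve $a$, choose a nonseparating $d$ with intersection number $i(a,d)>0$. The length of the $n$-th Dehn twist of $d$ about $a$ is asymptotic to $n\,i(a,d)\,\ell_{h_j}(a)$. So $\ell_{h_1}$ and $\ell_{h_2}$ agree on all simple curves, and $h_1,h_2$ define the same point of Teichm\"uller space \cite[Theorem 10.7]{FM}. After an isotopy, $g_2=f^2g_1$ with $f>0$.

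We finish as in \cite{Ka}. Equal marked length spectra imply that the distance functions on $\wt S$ differ by a bounded amount \cite{Fu}, and this applies by Proposition \ref{prop:MLS}. Hence the integral of $f$ along any $g_1$-geodesic segment of length $T$ is at least $T-\mathrm{const}$. Average over the Liouville measure, let $T\to\infty$, and then exchange the two metrics. This gives
\[
\int f\,d\mathrm{vol}_{g_1}\ge\int1\,d\mathrm{vol}_{g_1},\qquad \int f\,d\mathrm{vol}_{g_1}\ge\int f^2\,d\mathrm{vol}_{g_1}.
\]
Adding, we get $\int(f-1)^2\,d\mathrm{vol}_{g_1}\le0$, so $f=1$.
\end{proof}

\section{The proof of Theorem C and examples}\label{sec:C}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Anosov metrics have no conjugate points, and all their closed geodesics are hyperbolic. Theorem \ref{thm:wave} gives a bijection between the primitive unoriented closed geodesics of $g_1$ and $g_2$ that preserves lengths and normal forms. By Theorem \ref{thm:A}, it carries $\ell_{h_1}$ to $\ell_{h_2}$. So $h_1$ and $h_2$ have the same length spectrum with multiplicities, and by Huber's theorem the same Laplace spectrum \cite{Bu}. Only finitely many hyperbolic surfaces share a given spectrum \cite{Mc}. This proves (1).

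For (2), we impose two conditions on $h_1$:
\begin{enumerate}
\item[(a)] it is determined by its spectrum among hyperbolic surfaces;
\item[(b)] no simple closed geodesic has the same length as another primitive closed geodesic.
\end{enumerate}
Condition (a) holds outside a proper analytic subset of Teichm\"uller space \cite{Wo}. Two primitive curves that have equal length in every hyperbolic metric have the same intersection numbers with all simple curves \cite[Theorem 1.4]{Le}, so they coincide if one of them is simple. Hence (b) holds outside a countable union of proper analytic subsets.

By (1) and (a), we may identify the two surfaces so that $h_1=h_2$. By (b), our bijection then fixes every simple curve. Thus $\ell_{g_1}=\ell_{g_2}$ on simple curves, and Theorem \ref{thm:B} applies.
\end{proof}

\begin{ex}
Consider a cylinder $d\nu^2+f(\nu)^2dx^2$, $x\in\R/\mathbb Z$, where $f$ is proper, $f''>0$ and $\min f=L>0$. The annuli are $D_k=\{f\le k\}$, with
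\[
p=k\,dx+i\sqrt{k^2/f^2-1}\;d\nu .
\]
One sees directly that $t/k$ tends to the conformal modulus $\int d\nu/f$. For $f=L\cosh\nu$ we get $t=\pi(k/L-1)$, so $\chi\equiv L$, in agreement with Theorem \ref{thm:A}.
\end{ex}

\begin{ex}\label{ex:sharp}
Neither analyticity nor the genus bound can be dropped from Theorem \ref{thm:B}. The union of the simple closed geodesics of a hyperbolic surface is nowhere dense \cite{BS}. A small smooth perturbation supported outside its closure keeps the curvature negative and changes none of their lengths. In genus 2, an analytic hyperelliptic involution $\iota$ preserves every unoriented simple curve up to isotopy. So $g$ and $\iota^*g$ have the same simple lengths, although in general no isometry between them is isotopic to the identity.
\end{ex}

\begin{ex}
Every conformal class contains metrics as in Theorem \ref{thm:C}. Take a Banach space of analytic functions that is continuously and densely included in $C^\infty(S)$, and consider the open set of $f$ for which $e^{2f}h$ is negatively curved. The difference of the lengths of two distinct closed geodesics has nonzero differential in $f$. By Baire's theorem, the length spectrum is multiplicity-free for a dense set of such $f$. We do not know whether Theorem \ref{thm:C}(2) holds in the exceptional conformal classes.
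\end{ex}

\end{document}
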